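\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\e{\epsilon}
\def\pa{\partial}
\def\wg{\wedge}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\car{\operatorname{car}}
\def\diag{\operatorname{diag}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{cor}[thm]{Corollary}
\begin{document}

\begin{center}{\Large\textbf{On Morgan's angle conjecture for unions of two planes with small or equal angles, and the angle criterion modulo 2}}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\textbf{Abstract.}}

Morgan conjectured that the union of two $m$-planes is Almgren minimal exactly when their characteristic angles add up to at least $2\pi/3$. We prove this for all pairs whose angles lie below an absolute constant, and for all pairs with equal angles when $m\ge6$. We also prove that a pair with angles at most $\pi/6$ is area minimizing modulo 2 exactly when the angles add up to at least $\pi$. Finally, in every dimension, two angles of at least $2\pi/5$ suffice for Almgren minimality. The main tool is a projection along the flow of a calibration with singularities.

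\medskip
\centerline{\large\textbf{R\'esum\'e.}}

Nous d\'emontrons la conjecture de Morgan sur la minimalit\'e de l'union de deux $m$-plans lorsque leurs angles sont petits, ou bien \'egaux avec $m\ge6$. Nous obtenons aussi le crit\`ere optimal modulo 2 pour des angles au plus \'egaux \`a $\pi/6$, et une condition suffisante explicite en toute dimension.

\setcounter{section}{-1}
\section{Introduction}

In this paper we find the exact threshold at which the union of two planes becomes Almgren minimal, for planes whose angles are small or equal.

Almgren minimal sets \cite{Al76} are those whose measure cannot be lowered by a compactly supported Lipschitz deformation. They model soap films, and their singularities are described by minimal cones. In higher codimension the simplest candidate is the union of two distinct $m$-planes $P_1,P_2$ through the origin. Up to isometry, such a pair is determined by its characteristic angles
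$$\pi/2\ge\theta_1\ge\dots\ge\theta_m\ge0.$$
Morgan's angle conjecture (\cite{Mo93}, as stated in \cite[Section 1]{topo}) says that $P_1\cup P_2$ is Almgren minimal if and only if
\begin{equation}\label{conj}\theta_1+\dots+\theta_m\ge 2\pi/3.\end{equation}
The usual statement also asks that $\theta_1\le\theta_2+\dots+\theta_m+\pi/3$, but this follows from \eqref{conj}. The earlier results are as follows.

(1) For oriented planes, with area counted with multiplicity, the problem was solved by Nance \cite{Na87} and Lawlor \cite{La89}. In particular, the pair minimizes mass for both relative orientations exactly when $\sum\theta_j\ge\pi$. At equality it is the asymptotic cone of the Lawlor necks, whose uniqueness among stationary integral cycles was proved recently \cite{Lee,LW}. These results use calibrations, which do not control unoriented competitors or overlapping sheets.

(2) Lawlor \cite{La94} proved that \eqref{conj} is necessary.

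(3) Orthogonal pairs with $m\ge2$ are area minimizing mod 2 (Morgan \cite{Mo84}). Lawlor's curvature criterion \cite{La91} gives the same conclusion when the \emph{smallest} angle is at least twice a vanishing angle that depends on $m$. Minimality mod 2 forces $\sum\theta_j\ge\pi$, so neither result can approach \eqref{conj}.

(4) Liang proved that almost orthogonal pairs, and their products with Euclidean spaces, are Almgren minimal \cite{2p,topo,np}. No explicit angle is obtained there.

To our knowledge, no pair with equality in \eqref{conj} was known to be minimal. Here is our main result. The definitions are in Section 1.

\begin{thm}\label{A} There is an absolute constant $\theta_*>0$ with the following property. Let $P_1,P_2$ be distinct $m$-planes in $\R^n$. Suppose that $\theta_1\le\theta_*$, or that the nonzero angles are equal and at least six in number. Then the following are equivalent:

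$1^\circ$ $P_1\cup P_2$ is Almgren minimal;

$2^\circ$ the pair is size minimizing;

$3^\circ$ $\theta_1+\dots+\theta_m\ge2\pi/3$.
\end{thm}

The constant $\theta_*$ does not depend on $m$ or $n$, and nothing is assumed about the ratios of the angles. The same method gives the unoriented angle criterion in an explicit range.

\begin{thm}\label{B} If $\sum_j\min(\theta_j,\pi/6)\ge\pi$, then the pair is area minimizing mod 2, and hence Almgren minimal. A pair with $\theta_1\le\pi/6$ is area minimizing mod 2 if and only if $\sum_j\theta_j\ge\pi$.
\end{thm}

For large angles we have the following result, which applies already in $\R^4$.

\begin{thm}\label{C} If $m\ge2$ and $\theta_2\ge2\pi/5$, then $P_1\cup P_2$ is Almgren minimal.
\end{thm}

We do not prove the whole conjecture. For instance, the exact threshold for $m=2$ remains open.

The guiding idea comes from Liang's work on products \cite{product}. There a competitor is projected, along the flow of a calibration with singularities, into a set where it has codimension 1, and the paired calibrations of Brakke \cite{Br91} and Lawlor and Morgan \cite{LM94} are applied in that set. Two planes have no product structure, so we first need the intermediate set. It is the $(m+1)$-dimensional cone $\Sigma$ swept out by the dilates of a Lawlor neck. We retract onto $\Sigma$ along a nested family of quadrics, and then follow the flow of the special Lagrangian calibration \cite{HL} restricted to $\Sigma$. The main computation shows that this map does not increase area as soon as one scalar Riccati inequality holds for each angle.

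We also borrow other ideas. Retractions that collapse everything outside a wedge are due to Lawlor \cite{La91}. Counting points in fibres, as a substitute for calibration, goes back to \cite{Mo84,LM96,La98}. The use of sums mod 2 of the deformed pieces in Section 4 is taken from \cite{YXY,HLZ}.

Section 1 contains the definitions and a minimality criterion in terms of projections. In Section 2 we construct the projection and prove Theorem \ref{B}. Sections 3 and 4 prove Theorems \ref{A} and \ref{C}. Section 5 lists the resulting minimal cones.

\section{Definitions and preliminaries}

\subsection{Notation and three kinds of minimality}

Let $\ell\ge1$ be the number of nonzero angles. We choose orthonormal coordinates $(z,u,u')\in\C^\ell\times\R^{m-\ell}\times\R^{n-m-\ell}$ in which
$$P_1=\R^\ell\times\R^{m-\ell}\times\{0\},\qquad P_2=\rho(P_1),$$
where $\rho$ is the reflection $z_j\mapsto e^{i\theta_j}\bar z_j$.

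The norm $|\omega|$ of a form is its Euclidean norm, which bounds its value on unit simple vectors. Contraction with a vector $U$ is written $\iota_U$. If $\lambda$ is a 1-form, then $|\lambda\wg\omega|\le|\lambda||\omega|$; also $|\iota_U\omega|\le|U||\omega|$.

Chains are compactly supported and rectifiable, with coefficients in $\Z$ or $\Z_2$. The carrier $\car T$ is the rectifiable set where the multiplicity of $T$ is nonzero. Given $r>0$, let $\Delta_1=P_1\cap B(0,r)$ with a fixed orientation, let $\Delta_2=\rho_\sharp\Delta_1$, and put $|\Delta|=\H^m(\Delta_1)$.

\begin{defn} Each of the following conditions is required for all $r>0$.

$1^\circ$ $P_1\cup P_2$ is Almgren minimal if $\H^m(f(\Delta_1\cup\Delta_2))\ge2|\Delta|$ for every Lipschitz $f:\R^n\to\R^n$ that maps $B(0,r)$ into itself and is the identity outside it.

$2^\circ$ The pair is size minimizing if $\H^m(\car T)\ge2|\Delta|$ for every $\Z$-chain $T$ with $\pa T=\pa(\Delta_1+\Delta_2)$.

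$3^\circ$ The pair is area minimizing mod 2 if the same holds for $\Z_2$-chains.
\end{defn}

Reduction mod 2 gives $3^\circ\Rightarrow2^\circ$. Taking $T=f_\sharp(\Delta_1+\Delta_2)$ gives $2^\circ\Rightarrow1^\circ$.

\subsection{Paired projections}

\begin{defn} A projection is a continuous map $\Phi:\C^\ell\to\R^\ell$ which is locally Lipschitz on $\{\Phi\ne0\}$, together with a finite Borel partition of $\{\Phi\ne0\}$ and, for each piece, a $C^1$ map defined near that piece and equal to $\Phi$ on it. On each piece, $\omega_\Phi$ is the pullback of the volume form by this $C^1$ map. On $\{\Phi=0\}$ we put $\omega_\Phi=0$.
\end{defn}

Write $\hat\Phi(z,u,u')=(\Phi(z),u)\in\R^m$. On an $m$-rectifiable set $E$, put
$$J\Phi=|\langle\omega_\Phi\wg du_1\wg\dots\wg du_{m-\ell},T_xE\rangle|.$$
This is the tangential Jacobian of $\hat\Phi|_E$ at almost every point where $\Phi\ne0$. Hence $\int_EJ\Phi\,d\H^m$ is the integral over $y\in\R^m$ of the number of points of $E\cap\hat\Phi^{-1}(y)$.

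\begin{lem}\label{count} Let $\Phi$ be a projection and $S$ an $m$-cycle. For almost every $y\in\R^m$, the multiplicities of $S$ on $\hat\Phi^{-1}(y)$, counted with the sign of the Jacobian, add up to zero.
\end{lem}

\begin{proof} Let $\chi:\R^\ell\to\R^\ell$ be Lipschitz, zero on $B(0,\delta)$, the identity outside $B(0,2\delta)$, and such that $\chi(B(0,2\delta))\subset B(0,2\delta)$. The map $(\chi\circ\Phi(z),u)$ is locally Lipschitz. It pushes $S$ to a compactly supported $m$-cycle in $\R^m$, which is zero by the constancy theorem. The formula for the multiplicity of an image (\cite{Fe}, 4.1.30 and 4.2.26) gives the claim for almost all $y$ outside $\bar B(0,2\delta)\times\R^{m-\ell}$. Let $\delta\to0$.
\end{proof}

The next statement replaces the paired calibration of a triple junction.

\begin{pro}\label{pair} Let $\Phi,\Psi$ be projections and let $t\in[0,1]$. Suppose that

{\rm(a)} $\Phi\circ\rho=\Phi$, and at each point at least one of $\Psi$, $\Psi\circ\rho$ vanishes;

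{\rm(b)} on $\R^\ell$, $\Phi$ and $\Psi$ are linear, with determinants $t$ and $1-t/2$;

{\rm(c)} $|\omega_\Phi|\le1$ and $|\frac12\omega_\Phi\pm\omega_\Psi|\le1$ everywhere.

\noindent Then the pair is size minimizing. If $\Phi\equiv0$, it is area minimizing mod 2.
\end{pro}

\begin{proof} Let $\pa T=\pa(\Delta_1+\Delta_2)$, and split $\car T$ into the sets $E_o$ and $E_e$ of odd and even multiplicity. We apply Lemma \ref{count} to $T-\Delta_1-\Delta_2$.

By (a) and (b), $\Psi$ vanishes on $\rho(\R^\ell)$. So over almost every point of $\hat\Psi(\Delta_1)$ the multiplicities of $T$ add up to $\pm1$, and the fibre meets $E_o$. The same reasoning applies to $\Psi\circ\rho$. Thus
$$\int_{E_o}\big(J\Psi+J(\Psi\circ\rho)\big)\ge(2-t)|\Delta|.$$
Over almost every point of $\hat\Phi(\Delta_1)$ the multiplicities add up to $\pm2$. The fibre therefore contains a point of $E_e$ or two points of $E_o$, and
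$$\int_{E_e}J\Phi+\frac12\int_{E_o}J\Phi\ge t|\Delta|.$$
By (c), $J\Phi\le1$ and $\frac12J\Phi+J\Psi\le1$ almost everywhere on any rectifiable set. Using this on $E_o$ and on $\rho(E_o)$, together with (a), we get $\frac12J\Phi+J\Psi+J(\Psi\circ\rho)\le1$. Adding the two inequalities gives $\H^m(\car T)\ge2|\Delta|$.

If $\Phi\equiv0$, then $t=0$ and only the first inequality is needed. It also holds for $\Z_2$-chains.
\end{proof}

\section{Minimality modulo 2}

\subsection{Lawlor necks and the necessary conditions}

We parametrize the necks of \cite{La89} by a phase $\psi$. From now on $k=\cot\psi$, and primes denote derivatives.

\begin{lem}\label{curve} Let $0\le\psi_0<\Theta\le\pi/2$, and let $\vartheta_1\ge\dots\ge\vartheta_\ell>0$ have sum $2(\Theta-\psi_0)$. There are positive functions $w_1\ge\dots\ge w_\ell$ on $(0,\Theta]$ with
\begin{equation}\label{ode}\sum_jw_j=1,\qquad w_j'=2kw_j(w_j-\mu),\qquad\mu=\sum_iw_i^2,\end{equation}
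such that $\phi_j(\psi)=\int_{\psi_0}^\psi w_j$ satisfies $\phi_j(\Theta)=\vartheta_j/2$. Moreover $w_1$ is nondecreasing, and $w_j\to1/\ell$ as $\psi\to0$.
\end{lem}

\begin{proof} The flow preserves the standard closed simplex, each of its faces, and each set $\{w_i=w_j\}$. The map $w(\Theta)\mapsto\phi(\Theta)/(\Theta-\psi_0)$ is continuous by dominated convergence, and sends each face into itself. It therefore has degree one and is onto. An interior point has only interior preimages, and the $w_j$ are ordered like their integrals.

Since $w_\ell\le\mu\le w_1$, the function $w_1$ is nondecreasing and $w_\ell$ is nonincreasing. Also $(\log(w_1/w_\ell))'=2k(w_1-w_\ell)$ and $\log(w_1/w_\ell)\ge0$. As $k$ is not integrable at $0$, this forces $w_1-w_\ell\to0$.
\end{proof}

Put $W=\diag(w_j)$ and $e^{i\phi}=\diag(e^{i\phi_j})$. The next result is Lawlor's \cite{La89,La94}. We recall the proof in this notation.

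\begin{pro}\label{nec} $1^\circ$ If $\sum\theta_j<\pi$, the pair is not area minimizing mod 2.

$2^\circ$ If $\sum\theta_j<2\pi/3$, then $P_1\cup P_2$ is not Almgren minimal.
\end{pro}

\begin{proof} Suppose first that $\ell=m$. Apply Lemma \ref{curve} with $\vartheta_j=\theta_j$ and with $\Theta=\pi/2$ or $\pi/3$ respectively, so that $\psi_0>0$. Let $r_j'=-kw_jr_j$ and $r_j(\Theta)=w_j(\Theta)^{-1/2}$. The solid ellipsoid
$$K_\psi=\Big\{e^{i\phi}\xi:\ \xi\in\R^\ell,\ \sum\xi_j^2/r_j^2\le1\Big\}$$
has volume $v/\sin\psi$ for a constant $v$. By \eqref{ode}, $w_jr_j^2$ does not depend on $j$, so $e^{i\phi}W\xi$ is normal to $\pa K_\psi$. The boundary moves with velocity $(i-k)e^{i\phi}W\xi$, and $\int_{\pa K_\psi}|W\xi|=v/\sin\psi$ by the divergence theorem. Hence the tube $A=\bigcup_{\psi_0\le\psi\le\Theta}\pa K_\psi$ has area $v(\cot\psi_0-\cot\Theta)$.

The reflection $\rho$ fixes $K_\Theta$. We replace $K_{\psi_0}\cup\rho K_{\psi_0}$ by $A\cup\rho A$ in case $1^\circ$, and by $A\cup K_\Theta\cup\rho A$ in case $2^\circ$. In both cases the new area is $2v\cot\psi_0<2v/\sin\psi_0$. The first replacement keeps the boundary mod 2. The second is a deformation: map $K_{\psi_0}$ onto $A\cup K_\Theta$ by a Lipschitz map fixing $0$ and $\pa K_{\psi_0}$, extend to $P_1$ by the identity and to $P_2$ by symmetry, and then extend to the ambient space.

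If $\ell<m$, make this replacement for $|u|\le R$ and undo it for $R\le|u|\le R+1$. The gain is a positive multiple of $R^{m-\ell}$, and the cost is $O(R^{m-\ell-1})$.
\end{proof}

\subsection{The projection along the flow}

Take a solution from Lemma \ref{curve} with $\psi_0=0$. Let $c_j\ge0$ be smooth functions on $(0,\Theta]$ such that
\begin{equation}\label{ric}c_j'+c_j^2+2k\mu c_j+(3+4k^2)w_j^2\le0,\end{equation}
\begin{equation}\label{zero}\lim_{\psi\to0}c_j=\infty,\qquad c_j\tan\phi_j<2w_j\ \text{ for small }\psi.\end{equation}
Put $C=\diag(c_j)$. For $z\in\C^\ell$ and $\psi\in(0,\Theta]$, define real vectors by
$$\xi+i\eta=e^{-i\phi}z,\qquad X=W\xi,\qquad N=X+C\eta,$$
and set
$$Q(\psi,z)=X\cdot\eta+\tfrac12\eta\cdot C\eta,\qquad\Omega=\{z\ne0:Q(\Theta,z)\le0\}.$$
The forms $\alpha_j+i\beta_j=e^{-i\phi_j}dz_j$ give an orthonormal coframe. Write $\alpha=\alpha_1\wg\dots\wg\alpha_\ell$. Vectors of $\R^\ell$ are contracted against the $\alpha_j$. Since $\pa_\psi\xi=W\eta$ and $\pa_\psi\eta=-X$,
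\begin{equation}\label{D}D:=-\pa_\psi Q=N\cdot X-2kX\cdot(W-\mu)\eta-\tfrac12\eta\cdot C'\eta-|W\eta|^2.\end{equation}
Finally, for $\psi<\pi/2$ let $M(\psi)=\exp(-\int_0^\psi W(s)\tan s\,ds)$, so that $\det M=\cos\psi$.

\begin{pro}\label{proj} $1^\circ$ If $z\in\R^\ell\setminus\{0\}$, then $Q(\cdot,z)<0$; we put $\psi(z)=0$. For every other $z\in\Omega$, $Q(\cdot,z)$ has exactly one zero $\psi(z)$. The function $\psi$ is homogeneous of degree zero, locally Lipschitz, and smooth on $\Omega\setminus\R^\ell$ up to the boundary. There
\begin{equation}\label{dpsi}d\psi=\sum_j(p_j\alpha_j+q_j\beta_j),\qquad p=W\eta/D,\quad q=N/D.\end{equation}

$2^\circ$ Put $F(z)=M\xi$, evaluated at $\psi=\psi(z)$. Then $F$ is the identity on $\R^\ell$, and $|\omega_F|\le1$ wherever $0<\psi(z)<\pi/2$.
\end{pro}

The map $z\mapsto e^{i\phi}\xi$ retracts onto the cone $\Sigma=\bigcup_\psi e^{i\phi(\psi)}\R^\ell$. On $\Sigma$, the form $\re(dz_1\wg\dots\wg dz_\ell)$ is the pullback of the volume form by $M\xi$. So $F|_\Sigma$ is the projection along the flow of this calibration, as in \cite[Section 2]{product}.

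\begin{proof} Let $-R_j$ be the left side of \eqref{ric}. Put $V=X-kW\eta$ and $I=V\cdot W\eta$. Then
\begin{equation}\label{key}2(D+kI)=|V|^2+|N|^2+(1+k^2)|W\eta|^2+4k\mu Q+\sum_jR_j\eta_j^2.\end{equation}
Indeed, by \eqref{D}, the left side minus the first three terms on the right equals
$$\sum_j\Big[4k\mu X_j\eta_j-\big(c_j'+c_j^2+(3+4k^2)w_j^2\big)\eta_j^2\Big].$$

$1^\circ$ Where $Q=0$, \eqref{key} gives
$$2D\ge|X-2kW\eta|^2+|N|^2+|W\eta|^2\ge|X|^2+|W\eta|^2=|Wz|^2,$$
because each $X_j$ lies between $X_j-2kw_j\eta_j$ and $N_j$. So for $z\ne0$, $Q(\cdot,z)$ has negative derivative at each of its zeros.

If $z\notin\R^\ell$, then $Q\to+\infty$ as $\psi\to0$, by \eqref{zero}. If $z\in\R^\ell\setminus\{0\}$, then
$$Q=-\tfrac12\sum_jz_j^2\sin\phi_j\cos\phi_j\,(2w_j-c_j\tan\phi_j)$$
is negative for small $\psi$, and hence for all $\psi$. This proves the claims about the zeros. Smoothness and \eqref{dpsi} follow from the implicit function theorem. The sets $\{\psi<s\}=\{Q(s,\cdot)<0\}$ are open, so $\psi$ is continuous at $\R^\ell\setminus\{0\}$. The bound on $2D$ gives $|d\psi|^2\le2/D\le4/|Wz|^2$, so $\psi$ is locally Lipschitz.

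$2^\circ$ We have $dF_j=M_j(\alpha_j-\tan\psi\,V_j\,d\psi)$. Thus $\omega_F=\cos\psi\,\alpha-\sin\psi\,d\psi\wg\iota_V\alpha$. For any number $g$ and vector $U$,
\begin{equation}\label{norm}|g\alpha+d\psi\wg\iota_U\alpha|^2=(g+p\cdot U)^2+|q|^2|U|^2.\end{equation}
It follows that
$$1-|\omega_F|^2=\frac{\sin^2\psi}{D^2}\Big[(D+kI)^2-(1+k^2)I^2-|N|^2|V|^2\Big].$$
By \eqref{key} and the inequality of arithmetic and geometric means,
$$(D+kI)^2\ge|V|^2\big(|N|^2+(1+k^2)|W\eta|^2\big).$$
Since $|I|\le|V||W\eta|$, the bracket is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

By Proposition \ref{nec}, only the first assertion remains. Choose $\bar\theta\le\pi/6$ so that the numbers $\vartheta_j=\min(\theta_j,\bar\theta)$ add up to $\pi$. Apply Lemma \ref{curve} with $\psi_0=0$ and $\Theta=\pi/2$. The function $\phi_1$ is convex and $\phi_1(\pi/2)\le\pi/12$. Hence $6\phi_1(\psi)\le\psi$, and
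\begin{equation}\label{kK}0\le k\le\cot6\phi_1.\end{equation}

For $0<x\le\pi/12$, put $K=\cot6x$ and $\Gamma(x)=2K+\frac2{\sqrt3}\tan3x$. Differentiation gives
\begin{equation}\label{Gam}\Gamma'+\Gamma^2+2K\Gamma+3+4K^2=-9+4\sqrt3+\tfrac43\tan^23x<0.\end{equation}
In particular $(\arctan(\Gamma/2))'\le-1$. Since $\arctan(\Gamma(\pi/12)/2)=\pi/6$, we get
\begin{equation}\label{end}\Gamma(x)\ge2\tan(\pi/4-x).\end{equation}

Take $c_j=w_j\Gamma(\phi_1)$. By \eqref{ode}, the left side of \eqref{ric} is
$$w_j\big[w_1\Gamma'+w_j(\Gamma^2+2k\Gamma+3+4k^2)\big].$$
This is negative by \eqref{kK}, \eqref{Gam} and $w_j\le w_1$. Condition \eqref{zero} holds because $\phi_j\le\phi_1$ and $\Gamma(x)\tan x\to1/3$ as $x\to0$.

Let $\Psi=F$ where $Q(\pi/2,\cdot)<0$, and $\Psi=0$ elsewhere. Since $M(\psi)\to0$ as $\psi\to\pi/2$, $\Psi$ is continuous. It is a projection if on the piece $\R^\ell\setminus\{0\}$ we use the $C^1$ map $z\mapsto\re z$. By Proposition \ref{proj}, $|\omega_\Psi|\le1$.

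It remains to check that $\Psi$ and $\Psi\circ\rho$ are never both nonzero. Put $\delta_j=(\theta_j-\vartheta_j)/2$ and $\Gamma_0=\Gamma(\vartheta_1/2)$. If $\delta_j>0$, then $\vartheta_j=\vartheta_1$ and $\delta_j\le\pi/4-\vartheta_1/2$. So $\Gamma_0\ge2\tan\delta_j$ for all $j$, by \eqref{end}. Write $z_j=e^{i\theta_j/2}(x_j+iy_j)$, so that $\rho$ changes the sign of $y$. At $\psi=\pi/2$,
\begin{align*}
Q(z)+Q(\rho z)=\sum_jw_j\big[&(\Gamma_0\sin^2\delta_j+\sin2\delta_j)x_j^2\\
&+(\Gamma_0\cos^2\delta_j-\sin2\delta_j)y_j^2\big]\ge0.
\end{align*}
Thus $Q(z)$ and $Q(\rho z)$ are not both negative. Proposition \ref{pair} with $\Phi\equiv0$ finishes the proof.\qed

\section{Minimality down to the threshold $2\pi/3$}

We now prove Theorem \ref{A}. We already know that $2^\circ\Rightarrow1^\circ\Rightarrow3^\circ$. We shall take $\theta_*\le\pi/6$. Under either hypothesis, Theorem \ref{B} then covers the case $\sum\theta_j\ge\pi$. So assume
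$$\Theta:=\tfrac12\sum\theta_j\in[\pi/3,\pi/2).$$
We must construct $\Phi$ and $\Psi$ as in Proposition \ref{pair}.

\subsection{Equal angles}

Let $\theta_j=\theta$ for $j\le\ell$, with $\ell\ge6$. Rotate the coordinates so that $\rho$ is complex conjugation and the first plane is $e^{-i\theta/2}\R^\ell$. Where $\sum z_j^2\notin(-\infty,0]$, let $\zeta$ be the principal square root of $\sum z_j^2$, and put $v=\re(z/\zeta)/|\re(z/\zeta)|$.

The real and imaginary parts of $z/\zeta$ are orthogonal, and the real part is longer. So $v$ is a top eigenvector of $\re(z\bar z^{\,T})$. Up to a phase and a real rotation, $z=ae_1+ibe_2$ with $a>b\ge0$. At this point, writing $z=x+iy$,
$$dv_2=\frac{a\,dx_2+b\,dy_1}{a^2-b^2},\qquad dv_j=\frac{dx_j}a\quad(j\ge3).$$
Let $h=\re(\lambda\zeta^\ell)$ with $|\lambda|\le1$. Then $|dh|\le\ell(a^2-b^2)^{\ell/2-1}(a^2+b^2)^{1/2}$. With $s=b^2/a^2$ we obtain
\begin{equation}\label{iso}\big|\tfrac1\ell\,dh\wg v^*\mathrm{vol}_{S^{\ell-1}}\big|\le(1-s)^{\ell/2-2}(1+s)\le1.\end{equation}
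Where $h>0$, this form is the pullback of the volume form by $h^{1/\ell}v$.

Put $h_1=\re(e^{i\Theta}\zeta^\ell)$ where $|\ell\arg\zeta+\Theta|\le\pi/2$, and $h_1=0$ elsewhere. Put $h_2=h_1\circ\rho$. Both functions are continuous, and both vanish unless $|\arg\zeta|\le\pi/6$. Define
$$\Phi=(h_1+h_2)^{1/\ell}v,\qquad\Psi=\big(\tfrac12(h_1-h_2)_+\big)^{1/\ell}v,$$
extended by zero. These are projections satisfying (a). At $e^{-i\theta/2}x$ with $x$ real we have $h_1=|x|^\ell$, $h_2=0$ and $v=x/|x|$, so (b) holds with $t=1$.

Each of $h_1$, $h_2$, $h_1+h_2$ is piecewise of the form $\re(\lambda\zeta^\ell)$ with $|\lambda|\le1$, because $|e^{i\Theta}+e^{-i\Theta}|=2\cos\Theta\le1$. So \eqref{iso} gives (c).

\subsection{Small angles: the two projections}

Apply Lemma \ref{curve} with $\psi_0=0$ and $\vartheta_j=\theta_j$. The number $\e=w_1(\Theta)$ bounds $\mu$ and all the $w_j$. Since $(1/w_1)'\ge-2k$, we have $w_1\ge\e/(1+\log4)$ on $[\pi/6,\Theta]$. Integration gives $\e\le3\theta_1$. It is therefore enough to treat all $\e$ below an absolute constant.

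Take $c_j=c=\frac13(k-\cot\Theta)$. Then $0\le c\le k/3$ and $c'=-\frac13(1+k^2)$, so \eqref{ric} holds for $\e\le1/6$. Condition \eqref{zero} holds because $w_j\to1/\ell$. As $c(\Theta)=0$ and $\phi_j(\Theta)=\theta_j/2$, we have $Q(\Theta,\rho z)=-Q(\Theta,z)$. So $\Omega$ and $\rho\Omega$ cover $\C^\ell\setminus\{0\}$, and they meet along the smooth hypersurface $\{\psi=\Theta\}$. From now on everything is evaluated at $\psi=\psi(z)$.

Let $B=W(\Theta)$. For a positive function $G$ on $\Omega$, set
$$F_G=(G/\cos\psi)^BF,\qquad\text{where }x^B=\diag(x^{w_j(\Theta)}).$$
Put $Y=B\xi$ and $Z=W\eta+\tan\psi\,(Y-X)$. The differential of the $j$-th component of $F_G$ is a multiple of $\alpha_j+Z_jd\psi+Y_jdG/G$, and the product of the multipliers is $G$. So $F_G$ pulls the volume form back to
\begin{equation}\label{omG}\omega[G]=G\gamma+dG\wg\sigma,\end{equation}
where
$$\gamma=\alpha+d\psi\wg\iota_Z\alpha,\qquad\sigma=\iota_Y\alpha+d\psi\wg\iota_Z\iota_Y\alpha.$$
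We use \eqref{omG} to define $\omega[G]$ for $G$ of any sign. It is linear in $G$, and $\omega[\cos\psi]=\omega_F$.

Put $a=\Theta-\psi$, and consider the following functions of $\psi$:
$$g_0=\tfrac12+(2\cos\Theta-\tfrac12)\cos a,\qquad g_1=\cos\psi,\qquad g_2=g_0-g_1.$$
Since $0<\cos\Theta\le\frac12$ and $0\le1-\cos a\le\sin a$, they satisfy
\begin{equation}\label{slack}\begin{split}
g_0^2+g_0'^2&\le1-\tfrac12(1-\cos a),\\
g_2^2+g_2'^2&=1-\sin\Theta\sin a+(\tfrac12-\cos\Theta)(1-\cos a)\le1-\tfrac13\sin a.
\end{split}\end{equation}
Also $g_0\ge\cos\Theta$, and $g_1-g_2=2\sin\Theta\sin a-\frac12(1-\cos a)\ge\sin a$.

Away from $\Sigma$ these functions need two corrections. For $\psi\ge1/10$ put
$$s=\frac{\psi-1/10}{\Theta-1/10},\qquad L=X\cdot W\eta,$$
$$\nu=\frac{|\eta|^2}{|X|^2+|\eta|^2},\qquad\tau=\frac{4as\cos\Theta\;L}{|X|^2+|\eta|^2}.$$
With an absolute constant $\kappa\in(0,\frac12)$ to be chosen, define
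$$G_0=(1-\kappa s\nu)g_0+\tau,\qquad G_1=(1-\kappa s\nu)g_1.$$
The term $\tau$ will cancel an error of first order in $\eta$, and the term in $\kappa$ will absorb errors of second order. For $\psi\le1/10$ define
$$G_0=t\cos\psi,\qquad G_1=\cos\psi,\qquad t=g_0(1/10)/\cos(1/10).$$
Here $0<t<1$, because $g_0(0)\le3/4$ and $|g_0'|\le1/2$. The two definitions agree at $\psi=1/10$. Finally let
$$G_2=G_0-G_1,\qquad G_3=\tfrac12(G_1-G_2).$$
We have $|\tau|\le2\e a\cos\Theta$. So for small $\e$, $G_0>0$ on $\Omega$, while $G_3>0$ for $a>0$ and $G_3=0$ for $a=0$.

Let $\Psi=F_{G_3}$ on $\{\psi<\Theta\}$, and $\Psi=0$ elsewhere. Let $\Phi=F_{G_0}$ on $\Omega$. On $\{\psi=\Theta\}$ the reflection only changes the sign of $\eta$, and $\tau=0$, so $\Phi\circ\rho=\Phi$ there. We extend $\Phi$ to $\rho\Omega$ by this identity, and put $\Phi(0)=0$.

Both maps are projections; on $\R^\ell\setminus\{0\}$ we use the $C^1$ maps $t^B\re z$ and $(1-t/2)^B\re z$. They satisfy (a) and (b) of Proposition \ref{pair}. Since $\frac12G_0+G_3=G_1$ and $\frac12G_0-G_3=G_2$, condition (c) follows from the next lemma, which completes the proof of Theorem \ref{A}.

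\subsection{Small angles: the estimate}

\begin{lem} If $\kappa$ is a small enough absolute constant, and $\e$ is small enough in terms of $\kappa$ alone, then $|\omega[G_i]|\le1$ on $\Omega\setminus\R^\ell$ for $i=0,1,2$.
\end{lem}

\begin{proof} For $\psi<1/10$ the three forms are $t\omega_F$, $\omega_F$ and $(t-1)\omega_F$, and Proposition \ref{proj} applies. So fix a point with $\psi\ge1/10$. By homogeneity we may assume that $|X|^2+|\eta|^2=1$ at this point. Put $y=|\eta|\le1$. All constants in $O(\cdot)$ below are absolute; in particular they do not depend on $\ell$ or $\Theta$.

\emph{Step 1: basic bounds.} The numbers $k,c,c'$ are $O(1)$, and $L=O(\e y)$. By \eqref{ode}, $|\log(w_j(\Theta)/w_j(\psi))|\le2\e a\cot\psi$. Therefore
$$Y=X+O(\e a\cos\psi),\qquad Z=W\eta+O(\e a).$$
The equation $Q=0$ gives
$$X\cdot\eta=-\tfrac12cy^2,\qquad N\cdot\eta=\tfrac12cy^2,\qquad|N|=|X|.$$
So \eqref{D} becomes
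$$D=D_0-2kL+O(\e y^2),\qquad D_0=|X|^2+\Lambda y^2,$$
where $\Lambda=-\frac12(c'+c^2)\ge\frac16$. For small $\e$ we get $D\ge1/7$ and $D=1+O(y)$. Thus $p=O(\e y)$ and $|d\psi|^2=1+O(y)$, and $\gamma,\sigma$ are $O(1)$. Moreover $|X|^2/D_0\le1-y^2/6$, and hence
\begin{equation}\label{qX}|q|^2|X|^2=|X|^4/D^2\le1-\tfrac16y^2+4kL+O(\e y^2).\end{equation}

\emph{Step 2: the uncorrected forms.} Let $g$ be one of $g_0,g_1,g_2$, and write
$$\mathcal E=\e\,(a|g'|+a^2+y^2).$$
By \eqref{omG}, $\omega[g]=g\alpha+d\psi\wg\iota_U\alpha$, where
$$U=gZ+g'Y=g'X+gW\eta+O(\e a).$$
So $(g+p\cdot U)^2=g^2+2gg'L+O(\mathcal E)$ and $|U|^2=g'^2|X|^2+2gg'L+O(\mathcal E)$. With \eqref{norm} and \eqref{qX}, this gives
\begin{equation}\label{s2}|\omega[g]|^2\le g^2+g'^2-\tfrac16g'^2y^2+4g'(g+kg')L+O(\mathcal E).\end{equation}
For $g=g_1$ we have exactly $U=g'X+gW\eta$, and $g+kg'=0$. The same computation then gives
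\begin{equation}\label{s21}|\omega[g_1]|^2\le1-\tfrac16y^2\sin^2\psi+O(\e y^2).\end{equation}

\emph{Step 3: the corrections.} For a function $h$, let $\dot h=\langle dh,d\psi\rangle$, and let $\pa h$ be the vector with components $\langle dh,\alpha_j\rangle$. Then
$$\langle\omega[g],\omega[h]\rangle=h\langle\omega[g],\gamma\rangle+\langle\iota_{\nabla h}\omega[g],\sigma\rangle,\qquad\iota_{\nabla h}\omega[g]=\dot h\,\iota_U\alpha+O(|\pa h|).$$
By Step 1 it follows that
\begin{equation}\label{inner}\langle\omega[g],\omega[h]\rangle=gh+g'|X|^2\dot h+O\big(\e(a+y)(|h|+|\dot h|)+|\pa h|\big).\end{equation}
We have $d\eta_j=\beta_j-X_jd\psi$ and $dX_j=w_j\alpha_j+(2k(w_j-\mu)X_j+w_j^2\eta_j)d\psi$. In particular $dX$ has operator norm $O(\e)$.

First take $h=sg\nu$. Since
$$d\nu=|X|^2(2\eta\cdot\beta+cy^2d\psi)+O(\e y^2)$$
and $N\cdot\eta=O(y^2)$, we get $dh=O(y)$, $\dot h=O(y^2)$ and $\pa h=O(\e y^2)$. Thus $|\omega[sg\nu]|=O(y)$, and by \eqref{inner}
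\begin{equation}\label{nu}\langle\omega[g],\omega[sg\nu]\rangle=sg^2y^2+O\big((|g'|+\e)y^2\big).\end{equation}

Next take $h=\tau=O(\e ay)$. We have $(as)'=-1+O(a)$ and
$$d\Big(\frac L{|X|^2+|\eta|^2}\Big)=WX\cdot(\beta-Xd\psi)+O(\e y).$$
Hence $d\tau=O(\e(a+y))$, $\pa\tau=O(\e y(a+y))$, and
$$\dot\tau=-4L\cos\Theta+O(\e(a+y^2)).$$
Thus $|\omega[\tau]|=O(\e(a+y))$, and by \eqref{inner}
\begin{equation}\label{tau}\langle\omega[g],\omega[\tau]\rangle=-4g'L\cos\Theta+O(\mathcal E).\end{equation}

\emph{Step 4: conclusion.} Let $b$ denote a small positive absolute constant. By \eqref{s21} and \eqref{nu},
\begin{equation}\label{f1}|\omega[G_1]|^2\le1-by^2+O((\kappa+\e)y^2).\end{equation}

Now let $i=0$ or $2$, and $g=g_i$. Then $\omega[G_i]=\omega[g]-\kappa\,\omega[sg\nu]+\omega[\tau]$. We expand the square, use \eqref{s2}, \eqref{nu} and \eqref{tau}, and bound the term $O(\kappa|g'|y^2)$ by $\frac1{12}g'^2y^2+O(\kappa^2y^2)$. This gives
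\begin{equation}\label{master}\begin{split}
|\omega[G_i]|^2\le{}&g^2+g'^2-\big(\tfrac1{12}g'^2+2\kappa sg^2\big)y^2\\
&+4g'(g+kg'-2\cos\Theta)L+O(\kappa^2y^2+\mathcal E).
\end{split}\end{equation}

For $i=2$ we have $g=\cos\Theta+O(a)$ and $g'=\sin\Theta+O(a)$. So the term in $L$ is $O(\e a)$, and $a+g'^2$ is bounded below by a positive absolute constant. With \eqref{slack} we obtain
\begin{equation}\label{f2}|\omega[G_2]|^2\le1-b(a+y^2)+O\big(\kappa^2y^2+\e(a+y^2)\big).\end{equation}

For $i=0$ we have $g'=O(a)$. So the term in $L$ and $\mathcal E$ are both $O(\e(a^2+y^2))$. By \eqref{slack}, the number $S=1-g^2-g'^2$ is at least $a^2/5$. Also $S+sg^2$ is bounded below by a positive absolute constant: for small $a$ it is at least $s(1-g'^2)\ge1/2$, and otherwise $S$ alone suffices. Therefore
\begin{equation}\label{f0}|\omega[G_0]|^2\le1-b(a^2+\kappa y^2)+O\big(\kappa^2y^2+\e(a^2+y^2)\big).\end{equation}

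Choose first $\kappa$ and then $\e$ so small that the errors in \eqref{f1}, \eqref{f2} and \eqref{f0} are absorbed. The lemma follows.
\end{proof}

\section{Minimality for two large angles}

For Theorem \ref{C}, linear projections suffice. We need Morgan's torus lemma (see \cite{DHM}).

\begin{lem}\label{torus} Let $\varphi$ be a linear combination of forms $\lambda_1\wg\dots\wg\lambda_m$ on $\C^m$, where each $\lambda_j$ is a real linear form in $z_j$. Then the maximum of $\varphi$ on unit simple $m$-vectors is attained at some $e^{ix_1}e_1\wg\dots\wg e^{ix_m}e_m$.
\end{lem}

\begin{proof} For $m\ge2$, a unit simple $m$-vector can be written as
$$(\cos a\,v+\sin a\,f)\wg(\cos b\,v'+\sin b\,f')\wg f_3\wg\dots\wg f_m,$$
where all the vectors are orthonormal and $v,v'$ span the first factor $\C$. Only the two terms containing exactly one of $v,v'$ contribute to $\varphi$, and $|\cos a\sin b|+|\sin a\cos b|\le1$. So some maximizer has one factor in the first $\C$ and the others orthogonal to it. Contract with that factor and use induction.
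\end{proof}

\begin{proof}[Proof of Theorem \ref{C}] Regard $(z,u)$ as a point of $\C^m$, with coordinates $z_1,\dots,z_m$. For $r\in\{-1,0,1,2\}$, define a linear map $\pi_r:\R^n\to\R^m$ as follows. For $j=1,2$, its $j$-th component is $\im(e^{-ir\theta_j}z_j)$. For $j\ge3$, it is $\re z_j$ if $r$ is odd, and $\re(e^{-i\theta_j}z_j)$ if $r$ is even.

Let $J_r$ be the Jacobian of $\pi_r$ on an $m$-plane, and put $S=\sin\theta_1\sin\theta_2$. On $P_1$ we have $J_{-1}=J_1=S$ and $J_0=0$. On $P_2$ we have $J_0=J_2=S$ and $J_1=0$. We claim that on every $m$-plane,
\begin{equation}\label{three}J_{-1}+J_0+J_1\le2S,\qquad J_0+J_1+J_2\le2S,\qquad J_{-1}+J_2\le2S.\end{equation}

We apply Lemma \ref{torus} to each signed sum of the corresponding forms. It is then enough to consider the planes given there, on which $J_r\le\prod_{j=1}^2|\sin(x_j-r\theta_j)|$. For $\theta\in[2\pi/5,\pi/2]$ and any $x$,
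$$\sum_{r=-1}^1\sin^2(x-r\theta)\le\tfrac32+\tfrac12|1+2\cos2\theta|=2\sin^2\theta,$$
$$\sin^2(x+\theta)+\sin^2(x-2\theta)\le1+|\cos3\theta|\le2\sin^2\theta.$$
The Cauchy--Schwarz inequality now gives \eqref{three}.

Let $f$ be a deformation. Consider the $\Z_2$-chains $T_1=f_\sharp\Delta_1$, $T_2=f_\sharp\Delta_2$ and $T_3=T_1+T_2$, with carriers $E_1,E_2,E_3$. By the constancy theorem, their images under each $\pi_r$ equal those of $\Delta_1$, $\Delta_2$ and $\Delta_1+\Delta_2$. Hence
$$\int_{E_1}J_{-1}+\int_{E_2}J_2+\int_{E_3}(J_0+J_1)\ge4S|\Delta|.$$
Almost every point of $E_1\cup E_2$ belongs to exactly two of the three carriers. So by \eqref{three} the left side is at most $2S\,\H^m(E_1\cup E_2)$. Thus $\H^m(f(\Delta_1\cup\Delta_2))\ge2|\Delta|$.
\end{proof}

\section{New minimal cones}

\begin{exam} Let $m\ge6$ and $0<\theta\le\pi/2$. The cone $\R^m\cup e^{i\theta}\R^m$ is Almgren minimal if and only if $\theta\ge2\pi/(3m)$. It is area minimizing mod 2 if and only if $\theta\ge\pi/m$. For $m=6$ the two thresholds are 20 and 30 degrees.
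\end{exam}

\begin{exam} Consider the simplex of unordered angles $\theta_j\ge0$ with $\sum\theta_j=2\pi/3$. Theorem \ref{A} gives a minimal cone at each of its points, outside a subset of relative volume at most $m(1-3\theta_*/(2\pi))^{m-1}$. The uncovered part of the conjectured threshold is thus exponentially small in $m$.
\end{exam}

Finally, for arbitrary angles, the conjectured condition is sufficient up to a factor of four in every dimension.

\begin{cor} If $\theta_1+\dots+\theta_m\ge8\pi/3$, then $P_1\cup P_2$ is Almgren minimal.
\end{cor}

\begin{proof} Suppose that $\sum\min(\theta_j,\pi/6)<\pi$. Then at most five angles exceed $\pi/6$, each by at most $\pi/3$, so $\sum\theta_j<8\pi/3$. Hence the hypothesis of Theorem \ref{B} holds.
\end{proof}

\end{document}
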